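\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[DIV12]{typearea}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{How much of its past does TASEP remember?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu_t$ be the law at time $t$ of TASEP started from the step configuration. We show that the whole configuration at time $t$ resolves its past on the scale $t^{1/6}$, up to logarithmic factors. A smaller change of the running time or of the initial configuration is invisible in total variation, while larger changes can be detected. It follows that the Petrov--Saenz dynamics preserving $\mu_t$ has cutoff at time $\frac56\log t$. The proof uses the fact that the time reversal of TASEP is attractive.

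We also express the transition probabilities of the backwards Hammersley-type process through last passage percolation. This gives the directed landscape limit of the stationary dynamics, the hydrodynamic limit conjectured by Petrov and Saenz, and a classification of the entrance laws of the backwards process.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{TASEP}

In the Totally Asymmetric Simple Exclusion Process (TASEP), particles $x_1>x_2>\ldots$ on $\mathbb Z$ jump one step to the right at rate $1$ whenever the target site is empty. We consider configurations with $x_i=-i$ for all large $i$, and encode them by Young diagrams $\lambda$ with rows $\lambda_i=x_i+i$ and columns $\lambda'_j$. The step configuration is the empty diagram $\varnothing$.

Let $\Add\lambda$ and $\Rem\lambda$ be the sets of boxes which can be added to or removed from $\lambda$. Then TASEP adds each box of $\Add\lambda$ at rate $1$. We write $\bT_t$ for its semigroup, $A^T$ for its generator, $\lambda(t)$ for the process started from $\varnothing$, and $\mu_t=\bT_t(\varnothing,\cdot)$.

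The boundary of $\lambda(t)$ is close to the parabola $\sqrt i+\sqrt j=\sqrt t$ \cite{Ros81}. Its fluctuations have size $t^{1/3}$ \cite{Joh00}, and in windows of width $t^{2/3}$ they are described by the KPZ fixed point and the directed landscape \cite{MQR21}, \cite{DOV22}, \cite{DV21}. Here we study the law of the entire configuration in the total variation distance, denoted by $\|\cdot\|$.

\subsection{The backwards and the stationary dynamics}

Petrov and Saenz \cite{PS22} introduced the \emph{backwards Hammersley-type process} (BHP), in which $\lambda_i$ jumps to each of the values $\lambda_{i+1},\ldots,\lambda_i-1$ at rate $i$. Equivalently, the $j$-th column loses its last box at rate $\lambda'_j$, together with all later columns of the same length. Let $A^L$ and $\bL_\tau$ be the generator and the semigroup of the BHP. The main theorem of \cite{PS22} states that
\begin{equation}\label{eq:PS}
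\mu_t\,\bL_\tau=\mu_{e^{-\tau}t}.
\end{equation}
Hence the process with generator $tA^T+A^L$ preserves $\mu_t$. We call it the \emph{stationary dynamics}, and denote its semigroup by $\bP_s$.

The long time behavior of these processes was left open in \cite{PS22}. That paper raises the problems of convergence to equilibrium (Section 7.1), of asymptotic fluctuations (Section 1.7), of the hydrodynamic limit (Section 7.2), and of describing the entrance laws (Section 8.7). We solve these four problems for the processes on particle configurations in $\mathbb Z$. The first one, in its quantitative form, leads to a result about TASEP itself.

\subsection{Main results}

Let $Q_\ell$ be the $\ell\times\ell$ square diagram.

\begin{maintheorem}\label{thm:memory}
There is a constant $C$ such that for all $t\ge2$, $\delta\ge0$, $\ell\ge1$, and all diagrams $\kappa\subset Q_\ell$,
\begin{equation}\label{eq:forget}
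\|\mu_{t+\delta}-\mu_t\|\le C\,\frac{\delta\log t}{t^{1/6}},
\qquad
\|\bT_t(\kappa,\cdot)-\mu_t\|\le C\,\frac{\ell\log^2 t}{t^{1/6}}.
\end{equation}
Conversely, if $\delta,\ell\ge t^{1/6}\log^5t$ and $\kappa\supset Q_\ell$, then both distances tend to $1$ as $t\to\infty$.
\end{maintheorem}

The KPZ scaling limit does not see perturbations of size $o(t^{1/3})$. Theorem \ref{thm:memory} says that the configuration remembers much smaller ones, down to $t^{1/6}$, and that no statistic of the configuration does better.

\begin{maintheorem}\label{thm:cutoff}
Fix $M>0$, and let $d_t(s)=\sup\|\bP_s(\lambda,\cdot)-\mu_t\|$, where the supremum is over all $\lambda$ with at most $Mt$ rows. As $t\to\infty$,
\[
d_t\bigl(\tfrac56\log t-5\log\log t\bigr)\to1,
\qquad
d_t\bigl(\tfrac56\log t+3\log\log t\bigr)\to0 .
\]
\end{maintheorem}

For comparison, the first column $\lambda'_1$ alone evolves under $\bP_s$ as an $M/M/\infty$ queue. Its equilibrium is Poisson with mean $t$, and it mixes at time $\frac12\log t$.

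\subsection{Remark. Related results}

Sharp total variation results for exclusion processes are available on finite graphs; see \cite{LL19}, \cite{BN22} for the segment and \cite{SS22} for the circle. The question of whether a growth process remembers its seed has been studied for random trees \cite{BMR15}.

For TASEP on $\mathbb Z$, we are not aware of an earlier proof even of the qualitative statement $\|\bT_t(\kappa,\cdot)-\mu_t\|\to0$ for a fixed $\kappa\neq\varnothing$. The basic coupling does not give it. If $\kappa$ is a single box, the two coupled processes stay different forever with probability $1/3$ \cite{FGM09}.

\subsection{Idea of proof of Theorem \ref{thm:memory}}

The boundary of $\lambda(t)$ consists of about $t^{1/3}$ weakly dependent windows, and each of them measures $t$ with an error of order $t^{1/3}$. Averaging reduces the error to $t^{1/6}$. This explains the second half of the theorem.

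The first half has to exclude all other ways of reading the time from the configuration. We do this by bounding the Fisher information
\[
I(t)=\sum_\lambda\mu_t(\lambda)\,\psi_t(\lambda)^2,\qquad \psi_t=\partial_t\log\mu_t .
\]
The score $\psi_t$ has two opposite monotonicity properties. It is an \emph{increasing} function of $\lambda$, because the time reversal of TASEP is attractive. On the other hand, $\psi_t+1$ is a sum over the corners of $\lambda$ of nonnegative terms, and each term is \emph{decreasing} as long as its corner is kept in place. We use one description for each factor in $\psi_t(\psi_t+1)$ and apply the FKG inequality. This bounds $I(t)$ by an average of logarithmic derivatives of one-point distribution functions, which are of order $t^{-1/3}$. Attractiveness then reduces a change of the initial configuration to a change of time.

\subsection{Transition probabilities and scaling limits}

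To pass from Theorem \ref{thm:memory} to Theorem \ref{thm:cutoff} we solve the BHP for an arbitrary initial configuration. Put $p=e^{-\tau}$ and $q=1-p$. Let $\omega_v$, $v\in\mathbb Z_{\ge1}^2$, be independent with $\PP(\omega_v=k)=pq^k$ for $k\ge0$. Let $G^\omega(u,v)$ be the maximal weight of a directed lattice path from $u$ to $v$, endpoints included.

\begin{maintheorem}\label{thm:kernel}
For every $\lambda$, the measure $\bL_\tau(\lambda,\cdot)$ is the law of the diagram
\begin{equation}\label{eq:kernel}
\bigl\{(i,j)\colon\ i+G^\omega\bigl((1,k),(i,j)\bigr)\le\lambda'_k\ \text{ for all }1\le k\le j\bigr\}.
\end{equation}
Moreover, $\bP_s=\bL_s\,\bT_{t(1-e^{-s})}$.
\end{maintheorem}

The second assertion is a quick consequence of an intertwining relation from \cite{PS24}.

Theorem \ref{thm:kernel} also determines the fluctuations of the stationary dynamics. For $\rho\in(0,1)$, rescale a diagram near the point of the parabola with particle density $\rho$ by setting
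\begin{equation}\label{eq:scaling}
\hh^{t,\rho}[\lambda](x)=\frac{(\sqrt t-\sqrt k)^2-\lambda'_k}{a}-x^2,
\quad
a=\Bigl(\frac{t\rho^2}{1-\rho}\Bigr)^{1/3},
\quad
k=\Bigl\lfloor(1-\rho)^2\Bigl(t+\frac{2a^2x}{\rho}\Bigr)\Bigr\rfloor .
\end{equation}
Let $\mathcal L$ be the directed landscape \cite{DOV22}.

\begin{maintheorem}\label{thm:KPZ}
Let $\eta^t(s)$, $s\in\mathbb R$, be the stationary dynamics in equilibrium. For $s<0$ put $\rho_s=1-e^s$ and $T_s=e^{2s}/(1-e^s)$. As $t\to\infty$,
\[
\hh^{t,\rho_s}[\eta^t(s)](x)\ \longrightarrow\ T_s^{-1/3}\,\mathcal L\bigl(0,0;T_s^{2/3}x,T_s\bigr)
\]
in distribution, locally uniformly in $x$ and jointly for finitely many $s<0$.
\end{maintheorem}

Thus the fluctuations are created at the left end of the parabola and travel to the right, evolving as the narrow wedge KPZ fixed point with the clock $T_s$. The hydrodynamic limit and the entrance laws of the BHP are described in Theorems \ref{thm:hydro} and \ref{thm:entrance} below.

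\subsection*{Outline}

Section \ref{sec:LPP} collects facts on last passage percolation. In Section \ref{sec:mono} we establish the monotonicity properties of $\mu_t$. The two halves of Theorem \ref{thm:memory} are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Section \ref{sec:kernel} proves Theorems \ref{thm:kernel} and \ref{thm:cutoff}. Section \ref{sec:limits} treats the scaling limits and the entrance laws, and Section \ref{sec:open} lists open questions. The letters $c,C$ denote positive constants which may change from line to line.

\section{Last passage percolation}\label{sec:LPP}

This section recalls the known results that we use, and derives one estimate from them.

\subsection{Exponential weights}

Let $G(u,v)$ be the last passage time for independent rate $1$ exponential weights, and let $G(v)=G((1,1),v)$. TASEP started from $\kappa$ is realized as
\begin{equation}\label{eq:growth}
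\lambda^\kappa(t)=\kappa\cup\{v\notin\kappa\colon G(u,v)\le t\text{ for all }u\notin\kappa,\ u\le v\},
\end{equation}
which is increasing in $\kappa$. In particular, $\lambda(t)=\{v\colon G(v)\le t\}$. For $v=(m,n)$ put
\[
g(v)=(\sqrt m+\sqrt n)^2,\qquad \sigma(v)=(mn)^{-1/6}(\sqrt m+\sqrt n)^{4/3}.
\]
Note that $c\,g^{1/3}\le\sigma\le Cg^{1/2}$ on $\mathbb Z_{\ge1}^2$.

Let $m\ge n$. By \cite{Joh00} and \cite{DE02}, $G(m,n)$ has the law of the top eigenvalue of $W=B^{\mathsf T}B$. Here $B$ is an $n\times n$ lower bidiagonal matrix with independent positive entries, $B_{kk}^2\sim\mathrm{Gamma}(m-k+1)$ and $B_{k+1,k}^2\sim\mathrm{Gamma}(n-k)$. Uniformly in $v$ and $x\ge0$,
\begin{equation}\label{eq:tail}
\PP\bigl(|G(v)-g(v)|\ge x\sigma(v)\bigr)\le Ce^{-cx}.
\end{equation}
For $x\sigma\le g$ this is a weak form of \cite[Theorem 2]{LR10}. For larger $x$ it follows from Gaussian concentration for the norm of a complex Gaussian matrix.

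For large $t$ put $\Lambda=C_0\log t$, and call a box $v$ \emph{critical} if $|g(v)-t|\le\Lambda\sigma(v)$. By \eqref{eq:tail} and the bound $\sigma\le Cg^{1/2}$, we can fix $C_0$ so large that
\begin{equation}\label{eq:noncritical}
\sum_{v\text{ not critical}}g(v)^4\;\PP\bigl(\one_{G(v)\le t}\ne\one_{g(v)\le t}\bigr)^{1/2}\le t^{-10}.
\end{equation}

\subsection{One-point scores}

Let $F_v(t)=\PP(G(v)\le t)$ and $r_v(t)=F_v'(t)/F_v(t)$.

\begin{lemma}\label{lem:hazard}
For $v=(m,n)$, the function $\log F_v$ is concave, and $r_v(t)\le mn/t$. If $1\le x\le c\sqrt{g(v)}$ and $t\ge g(v)-x\sigma(v)$, then $r_v(t)\le Cx^2/\sigma(v)$.
\end{lemma}

\begin{proof}
The passage time is a convex function of weights with a log-concave density, so $\log F_v$ is concave by Pr\'ekopa's theorem \cite{Pre73}. Rescaling the $mn$ weights by $t$ shows that $t^{-mn}F_v(t)$ decreases, which gives $r_v\le mn/t$.

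For $t\ge g-x\sigma$, concavity gives $r_v(t)\le-(x\sigma)^{-1}\log F_v(g-2x\sigma)$. So it suffices to prove
\begin{equation}\label{eq:lowertail}
F_v(g-x\sigma)\ge e^{-Cx^3},\qquad 1\le x\le c\sqrt g .
\end{equation}
Bounds of this type are known \cite{LR10}, \cite{BGHK21}; we include a short proof.

Assume $m\ge n$, so that $\sigma\asymp m^{1/2}n^{-1/6}$. Let $A$ be a large constant, $K=\lceil Axn^{1/3}\rceil$, and $\epsilon=Ax\sigma/g$. We have $\epsilon\le\frac12$ if $c$ is small. Multiply the first $\min(2K,n)$ columns of $B$ by $\sqrt{1-\epsilon}$, and let $\tilde W$ be the resulting version of $W$. The relative entropy of the new law of $B$ with respect to the old one is at most $4Km\epsilon^2\le Cx^3$. By the entropy inequality, \eqref{eq:lowertail} follows once we show that $\|\tilde W\|_{\rm op}\le g-x\sigma$ with probability at least $\frac12$.

If $2K\ge n$, then $\tilde W=(1-\epsilon)W$, and this follows from \eqref{eq:tail}. Otherwise, take $C/K$-Lipschitz functions $\chi_1,\chi_2$ on $\{1,\ldots,n\}$, supported in $[1,2K]$ and $(K,n]$, with $\chi_1^2+\chi_2^2=1$. The tridiagonal matrix $\tilde W-\chi_1\tilde W\chi_1-\chi_2\tilde W\chi_2$ has zero diagonal, and its other entries are at most $CK^{-2}W_{k,k+1}$ in absolute value. Therefore
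\[
\|\tilde W\|_{\rm op}\le\max\bigl\{(1-\epsilon)\|W\|_{\rm op},\ \|W^{>K}\|_{\rm op}\bigr\}+CK^{-2}\max_kW_{k,k+1},
\]
where $W^{>K}$ is the principal submatrix with indices above $K$. This submatrix is the model for $(m-K,n-K)$, and $g(m-K,n-K)\le g-K\sqrt{m/n}\le g-cAx\sigma$. With probability at least $0.9$ we have $\max_kW_{k,k+1}\le C\sqrt{mn}$, and then the last term is at most $C\sigma$. Applying \eqref{eq:tail} to both norms and taking $A$ large finishes the proof.
\end{proof}

\subsection{The Airy sheet}\label{sub:sheet}

For the geometric weights $\omega$, the analogues of $g$ and $\sigma$ are \cite{Joh00}
\begin{equation}\label{eq:geom}
g_q(m,n)=\frac{(\sqrt m+\sqrt{qn})^2}{p}-m,\qquad
\sigma_q(m,n)=\frac{q^{1/6}(\sqrt m+\sqrt{qn})^{2/3}(\sqrt n+\sqrt{qm})^{2/3}}{p\,(mn)^{1/6}} .
\end{equation}
In particular, $G^\omega/g_q\to1$ in probability in each fixed direction.

Both models converge to the directed landscape uniformly on compact sets \cite{DV21}. We need the following consequence, in which $g,\sigma$ refer to the model in question. Take a segment with displacement $(m,n)$, of length of order $N\to\infty$ and of fixed positive slope. Define the \emph{transversal coordinate} of a point $u$ with displacement $(i,j)$ from the start of the segment by
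\[
\xi(u)=\bigl(j-in/m\bigr)\Bigl(\frac{-\partial_n^2g(m,n)}{2\sigma(m,n)}\Bigr)^{1/2}.
\]
Then, in a suitable coupling,
\begin{equation}\label{eq:sheet}
\frac{G(u,v)-g(v-u)}{\sigma(m,n)}=\mathcal L\bigl(\xi(u),0;\xi(v),1\bigr)+\bigl(\xi(u)-\xi(v)\bigr)^2+o(1)
\end{equation}
in probability, uniformly over $u$ and $v$ within $O(N^{2/3})$ of the two ends of the segment.

\section{Time reversal and monotonicity}\label{sec:mono}

Here we obtain the two descriptions of the score $\psi_t$. Diagrams are ordered by inclusion.

\subsection{The probability of a configuration}

\begin{lemma}\label{lem:identity}
We have $\mu_t(\lambda)=e^{-t}\,\PP(\lambda\subset\lambda(t))$. In particular, $\mu_t(\lambda)$ is decreasing in $\lambda$. Moreover,
\begin{equation}\label{eq:score}
\psi_t(\lambda)+1=\sum_{v\in\Rem\lambda}c_v(\lambda),\qquad c_v(\lambda):=\frac{\mu_t(\lambda-v)}{\mu_t(\lambda)}-1\ge0 .
\end{equation}
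\end{lemma}

\begin{proof}
Since $|\Add\lambda|=|\Rem\lambda|+1$, the forward Kolmogorov equation says that $\Phi_t=e^t\mu_t$ solves
\[
\partial_t\Phi_t(\lambda)=\sum_{v\in\Rem\lambda}\bigl(\Phi_t(\lambda-v)-\Phi_t(\lambda)\bigr),\qquad\Phi_0=\one_\varnothing .
\]
Dividing by $\Phi_t(\lambda)$ gives the identity in \eqref{eq:score}. The display is also the backward equation of the process which deletes each removable box at rate $1$. So $\Phi_t(\lambda)$ is the probability that this process empties $\lambda$ by time $t$. The emptying time is the maximal weight of a directed path inside $\lambda$, which has the law of $\max_{v\in\lambda}G(v)$.
\end{proof}

Rescaling the weights as in Lemma \ref{lem:hazard}, we get $0\le\psi_t+1\le|\lambda|/t$. Under $\mu_t$ both $\lambda_1$ and $\lambda'_1$ are Poisson variables, so all moments of $\psi_t$ are finite, locally uniformly in $t>0$. This justifies the exchanges of sums and derivatives below.

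\begin{lemma}\label{lem:lattice}
For $t>0$ and all $\lambda,\nu$, we have $\mu_t(\lambda\cup\nu)\,\mu_t(\lambda\cap\nu)\ge\mu_t(\lambda)\,\mu_t(\nu)$.
\end{lemma}

\begin{proof}
Choose $N$ larger than the number of rows of $\lambda\cup\nu$. The first $N$ rows of $\lambda(t)$ have the law of the edge $(\lambda^{(k)}_k)_{k\le N}$ of a Schur process; see \cite{BF14} or \cite[Section 3]{PS22}. This process gives an integer array $(\lambda^{(k)}_j)_{j\le k\le N}$ with nonnegative entries a weight proportional to
\[
\prod_{j\le k<N}\one_{\lambda^{(k+1)}_{j+1}\le\lambda^{(k)}_j\le\lambda^{(k+1)}_j}\ \prod_{i<j}(y_i-y_j)_+\ \prod_i\frac{t^{y_i}}{y_i!},
\qquad y_i=\lambda^{(N)}_i+N-i .
\]
This is a product of functions of one coordinate and of log-concave functions of differences of two coordinates. Hence it is log-supermodular, and so is each of its marginals \cite{KR80}.
\end{proof}

Let $D_v=\{\lambda\colon v\in\Rem\lambda\}$. This set is closed under unions and intersections. If $\nu\subset\lambda$ both lie in $D_v$, then Lemma \ref{lem:lattice} applied to $\nu$ and $\lambda-v$ gives $c_v(\nu)\ge c_v(\lambda)$. That is,
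\begin{equation}\label{eq:decreasing}
c_v\text{ is decreasing on }D_v .
\end{equation}

\subsection{Attractiveness}

\begin{proposition}\label{prop:attractive}
For $0<r<t$, the conditional law of $\lambda(r)$ given $\lambda(t)=\lambda$ is stochastically increasing in $\lambda$.
\end{proposition}

\begin{proof}
Read backwards from time $t$, the trajectory is a Markov chain. At time $r$ it deletes $v\in\Rem\nu$ from its current state $\nu$ at rate $\mu_r(\nu-v)/\mu_r(\nu)$.

Let $\nu\subset\hat\nu$ be the states of two copies of this chain. The order can only be violated by the deletion from $\hat\nu$ of a box $v\in\nu$. Such a box is also removable from $\nu$, and by \eqref{eq:decreasing} at time $r$ its deletion rate in $\nu$ is at least that in $\hat\nu$. So we can couple the two copies so that $v$ is deleted from $\nu$ whenever it is deleted from $\hat\nu$. This coupling preserves the order.
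\end{proof}

\begin{corollary}\label{cor:MLR}
For every $\kappa$ and $t>0$, the ratio $\bT_t(\kappa,\lambda)/\mu_t(\lambda)$ is increasing in $\lambda$. In particular, $\psi_t$ is increasing, and it has mean zero under $\mu_t$.
\end{corollary}

\begin{proof}
As $r\to0$ we have $\mu_r(\nu)\asymp r^{|\nu|}$ for each $\nu$. Hence
\[
\frac{\PP\bigl(\lambda(r)\supset\kappa\mid\lambda(t)=\lambda\bigr)}{\mu_r(\kappa)}
=\sum_{\kappa\subset\nu\subset\lambda}\frac{\mu_r(\nu)\,\bT_{t-r}(\nu,\lambda)}{\mu_r(\kappa)\,\mu_t(\lambda)}
\ \longrightarrow\ \frac{\bT_t(\kappa,\lambda)}{\mu_t(\lambda)},
\]
and the left-hand side is increasing in $\lambda$ by Proposition \ref{prop:attractive}. The backward Kolmogorov equation at $\varnothing$ gives $\psi_t+1=\bT_t(Q_1,\cdot)/\mu_t$, which implies the last claim.
\end{proof}

\section{Fisher information and loss of memory}\label{sec:upper}

In this section we prove \eqref{eq:forget}. The symbols $\PP$ and $\EE$ refer to $\lambda\sim\mu_t$ unless another variable is indicated.

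\subsection{Reduction to one-point distributions}

The next inequality is the key step. Put
\[
\pi_v=\PP(v\in\Add\lambda)-\PP(v\in\Rem\lambda).
\]

\begin{proposition}\label{prop:key}
The numbers $\pi_v$ form a probability distribution on boxes, and
\[
I(t)\le\sum_v\pi_v\,r_v(t).
\]
\end{proposition}

\begin{proof}
By the definition of $c_v$ we have $\pi_v=\EE[c_v;D_v]\ge0$. Also $\sum_v\pi_v=1$, because $|\Add\lambda|-|\Rem\lambda|=1$. Using $\EE\psi_t=0$ and \eqref{eq:score}, we get
\[
I(t)=\EE\bigl[\psi_t(\psi_t+1)\bigr]=\sum_v\EE\bigl[\psi_t\,c_v;D_v\bigr].
\]
By Lemma \ref{lem:lattice}, the restriction of $\mu_t$ to any sublattice of diagrams satisfies the FKG inequality \cite{FKG71}. (For an infinite sublattice, restrict to subdiagrams of $Q_N$ and let $N\to\infty$.)

On the sublattice $D_v$, the function $\psi_t$ is increasing and $c_v$ is decreasing. Therefore
\[
\EE\bigl[\psi_t\,c_v;D_v\bigr]\le\pi_v\,\EE[\psi_t\mid D_v].
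\]
Next, $D_v$ is a decreasing subset of the sublattice $\{\lambda\colon v\in\lambda\}$. A second application of the FKG inequality gives
\[
\EE[\psi_t\mid D_v]\le\EE[\psi_t\mid v\in\lambda]=\partial_t\log\PP(v\in\lambda(t))=r_v(t).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:Fisher}
For $t\ge2$ we have $I(t)\le Ct^{-1/3}\log^2t$.
\end{corollary}

\begin{proof}
We may assume that $t$ is large. We split the boxes $v=(m,n)$ into three groups.

If $g(v)<t/2$, then $F_v(3t/4)\ge\frac12$ by \eqref{eq:tail}, and concavity of $\log F_v$ gives $r_v(t)\le C/t$.

If $t/2\le g(v)\le t+\Lambda\sigma(v)$, then Lemma \ref{lem:hazard} gives $r_v(t)\le C\Lambda^2/\sigma(v)\le C\Lambda^2t^{-1/3}$.

For the remaining boxes we use $\pi_v\le\PP(v\in\Add\lambda)=F'_v(t)$. It gives $\pi_vr_v(t)\le(mn/t)^2F_v(t)$, and the sum of these terms is negligible by \eqref{eq:noncritical}.
\end{proof}

\subsection{Proof of the upper bounds in Theorem \ref{thm:memory}}

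The first bound in \eqref{eq:forget} follows from Corollary \ref{cor:Fisher} and
\[
\|\mu_{t+\delta}-\mu_t\|\le\frac12\int_t^{t+\delta}\sum_\lambda\mu_r(\lambda)|\psi_r(\lambda)|\,dr\le\frac12\int_t^{t+\delta}\sqrt{I(r)}\,dr .
\]

For the second bound, let $U=\{\lambda\colon\bT_t(\kappa,\lambda)>\mu_t(\lambda)\}$. By Corollary \ref{cor:MLR}, this is an increasing set. (Increasing densities are used in a similar way for monotone spin systems \cite{PW13}.) By \eqref{eq:growth}, $\bT_t(\nu,U)$ is increasing in $\nu$. Hence for every $\delta$,
\[
\mu_{t+\delta}(U)\ge\PP(\lambda(\delta)\supset\kappa)\,\bT_t(\kappa,U)\ge\bT_t(\kappa,U)-\PP(G(\ell,\ell)>\delta).
\]
It follows that
\[
\|\bT_t(\kappa,\cdot)-\mu_t\|=\bT_t(\kappa,U)-\mu_t(U)\le\|\mu_{t+\delta}-\mu_t\|+\PP(G(\ell,\ell)>\delta).
\]
Take $\delta=C\ell\log t$ with a large $C$. By \eqref{eq:tail} the last probability is at most $1/t$, and \eqref{eq:forget} follows.\qed

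\section{Reading the time from the configuration}\label{sec:lower}

Here we prove the second half of Theorem \ref{thm:memory}. For $v=(m,n)$ put $|v|=m+n$ and $\alpha(v)=m/|v|$. Our statistic is the number $X(\lambda)$ of boxes of $\lambda$ in the cone $\mathcal K=\{v\colon\frac13\le\alpha(v)\le\frac23\}$. Throughout the section $t$ is large.

\subsection{The mean}

\begin{lemma}\label{lem:mean}
We have $\frac{d}{dt}\EE X(\lambda(t))\ge ct$.
\end{lemma}

\begin{proof}
The BHP never increases $X$, and it deletes the last box of the $j$-th column at rate at least $\lambda'_j$. Differentiating \eqref{eq:PS} at $\tau=0$ and using Fatou's lemma, we get
\[
t\,\frac{d}{dt}\EE X(\lambda(t))\ge\EE\sum_j\lambda'_j(t)\,\one_{(\lambda'_j(t),j)\in\mathcal K}.
\]
By the limit shape theorem, with high probability the sum contains at least $ct$ terms of size at least $ct$.
\end{proof}

\subsection{The variance}

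Let $\mathcal E$ be the event that $|G(u,v)-g(d)|\le\Lambda\sigma(d)$, where $d=v-u+(1,1)$, for all $u\le v$ in $[1,2t]^2$. Enlarging $C_0$, we have $\PP(\mathcal E^c)\le t^{-10}$ by \eqref{eq:tail}. The next lemma is a version, with logarithmic losses, of the local transversal fluctuation bound of \cite{BSS19}.

\begin{lemma}\label{lem:geodesic}
On $\mathcal E$, consider a geodesic in $[1,2t]^2$ whose displacement $d$ satisfies $\alpha(d)\in[\frac14,\frac34]$. After $r$ steps it is within distance $C(\Lambda r^{2/3}+\Lambda^4)$ of the segment joining its endpoints.
\end{lemma}

\begin{proof}
First take any geodesic with $\alpha=\alpha(d)\in[\frac15,\frac45]$. Cut it into two pieces with displacements $d_1,d_2$, where $|d_1|\ge|d|/2$, and put $\alpha_k=\alpha(d_k)$. We have $g(d)=|d|\bigl(1+2\sqrt{\alpha(1-\alpha)}\bigr)$, and the second derivative of the function in parentheses is at most $-4$. Thus
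\[
g(d)-g(d_1)-g(d_2)\ge2\sum_k|d_k|(\alpha_k-\alpha)^2 .
\]
On $\mathcal E$, the weight of the whole geodesic is at least $g(d)-C\Lambda|d|^{1/3}$. The weight of the $k$-th piece is at most $g(d_k)+C\Lambda|d|^{1/3}$ if $\alpha_k\in[\frac1{10},\frac9{10}]$. Otherwise it is at most
\[
g(d_k)+C\Lambda\sqrt{1+|d_k|}\le g(d_k)+|d_k|(\alpha_k-\alpha)^2+C\Lambda^2 .
\]
Combining these bounds gives $|d_1|(\alpha_1-\alpha)^2\le C\Lambda^2|d|^{1/3}$, so $|\alpha_1-\alpha|\le C\Lambda|d|^{-1/3}$.

Now let $r\ge\Lambda^4$. Apply this estimate to the initial pieces of the given geodesic of lengths $\min(2^lr,|d|)$, going from the longest to the shortest. The changes of direction sum to at most $C\Lambda r^{-1/3}=o(1)$. So all the directions stay in $[\frac15,\frac45]$, and the claim follows. For $r<\Lambda^4$ it is trivial.
\end{proof}

\begin{lemma}\label{lem:cov}
For critical boxes $u,v\in\mathcal K$ with $\varphi=|\alpha(u)-\alpha(v)|$, we have
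\[
\Cov\bigl(\one_{G(u)\le t},\one_{G(v)\le t}\bigr)\le C\min\bigl(1,\Lambda^6t^{-1/3}/\varphi\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $\varphi\ge\Lambda^3t^{-1/3}$. Put $R=\Lambda^6\varphi^{-3}$, so that $\Lambda^6\le R\le t/\Lambda^3$. The line through the origin with direction $\frac12(\alpha(u)+\alpha(v))$ bounds two open half-planes $H_u\ni u$ and $H_v\ni v$. Let $u_0$ be a lattice point nearest to $Ru/|u|$. Let $\tilde G(u)$ be $g(u_0)$ plus the maximal weight of a path from $u_0$ to $u$ inside $H_u$. Define $\tilde G(v)$ in the same way. These two variables are independent.

We claim that on $\mathcal E$,
\begin{equation}\label{eq:approx}
|G(u)-\tilde G(u)|\le b:=C\Lambda^2R^{1/3}=C\Lambda^4/\varphi,
\end{equation}
and likewise for $v$. The point of the segment $[u_0,u]$ at distance $r$ from $u_0$ is at distance at least $c\varphi(R+r)\ge c\Lambda^2(R+r)^{2/3}$ from the boundary of $H_u$. By Lemma \ref{lem:geodesic}, the geodesic from $u_0$ to $u$ stays in $H_u$, so $\tilde G(u)=g(u_0)+G(u_0,u)$. Concatenating paths at $u_0$ gives $G(u)\ge\tilde G(u)-C\Lambda R^{1/3}$.

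For the opposite bound, let $z$ be the point with $|z|=\lfloor2R\rfloor$ on the geodesic from $(1,1)$ to $u$. By Lemma \ref{lem:geodesic} it lies within $C\Lambda R^{2/3}$ of $2u_0$. Hence
\[
G(u)-G(u_0,u)\le G(z)-G(u_0,z)\le g(z)-g(z-u_0)+C\Lambda R^{1/3}\le g(u_0)+C\Lambda^2R^{1/3},
\]
where the last step is a second order Taylor expansion. This proves \eqref{eq:approx}.

By \eqref{eq:approx} and independence,
\[
\PP\bigl(G(u)\le t,\ G(v)\le t\bigr)\le F_u(t+2b)\,F_v(t+2b)+3\,\PP(\mathcal E^c).
\]
Finally, Lemma \ref{lem:hazard} gives $F'_u,F'_v\le C\Lambda^2t^{-1/3}$ on $[t,\infty)$.
\end{proof}

\begin{proposition}\label{prop:var}
We have $\Var X(\lambda(t))\le Ct^{7/3}\log^9t$.
\end{proposition}

\begin{proof}
By \eqref{eq:noncritical}, the boxes which are not critical contribute $o(1)$ to the standard deviation. There are $O(\Lambda\varphi t^{4/3})$ critical boxes in $\mathcal K$ whose directions lie in a given interval of length $\varphi\ge t^{-1/3}$. For a fixed $u$, summing Lemma \ref{lem:cov} over dyadic ranges of $\varphi$ gives $O(\Lambda^7t\log t)$. There are $O(\Lambda t^{4/3})$ choices of $u$.
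\end{proof}

\subsection{Proof of the lower bounds in Theorem \ref{thm:memory}}

Put $\delta_0=\frac12t^{1/6}\log^5t$. The means of $X$ under $\mu_t$ and $\mu_{t+\delta_0}$ differ by at least $ct^{7/6}\log^5t$, while both standard deviations are $O(t^{7/6}\log^{9/2}t)$. By Chebyshev's inequality there is an increasing set $U$ of the form $\{X\ge x\}$ with $\mu_t(U)\to0$ and $\mu_{t+\delta_0}(U)\to1$. Then $\mu_{t+\delta}(U)\to1$ for all $\delta\ge\delta_0$.

Now let $\kappa\supset Q_\ell$ with $\ell\ge2\delta_0$. With probability tending to $1$, the first $\ell$ weights of the first row sum to more than $\delta_0$, and the same holds for the first column. A path avoiding $Q_\ell$ can be extended back to $(1,1)$ through one of these two strings of boxes. By \eqref{eq:growth}, we then have $\lambda^\kappa(t)\supset\lambda(t+\delta_0)$. Hence $\bT_t(\kappa,U)\to1$.\qed

\medskip

Lemma \ref{lem:mean}, Proposition \ref{prop:var} and the Cram\'er--Rao inequality also give $I(t)\ge ct^{-1/3}\log^{-9}t$. Together with Corollary \ref{cor:Fisher}, this shows that $I(t)=t^{-1/3+o(1)}$.

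\section{Transition probabilities and cutoff}\label{sec:kernel}

In this section we prove Theorems \ref{thm:kernel} and \ref{thm:cutoff}.

\subsection{An intertwining relation}

Fix $n$, and consider diagrams with at most $n$ columns, with the convention $\lambda_0=n$. For $p\in[0,1]$ let $\bB_p=\bB^{(n)}_p$ be the following Markov map. The columns $j=1,\ldots,n$ are updated in this order. Each of them gains a box with probability $p$, unless this makes it longer than the updated column $j-1$. In terms of rows,
\[
\bB_p(\lambda,\nu)=\prod_{i\ge1}w_i,\qquad
w_i=p^{\nu_i-\lambda_i}(1-p)^{\one_{\nu_i<\lambda_{i-1}}}\,\one_{\lambda_i\le\nu_i\le\lambda_{i-1}} .
\]
For $p=1$ this map inserts a new first row of length $n$.

The next relation belongs to the family of intertwinings derived in \cite{PS24} from the Yang--Baxter equation. We check it directly.

\begin{lemma}\label{lem:Lax}
We have $\bB_p\,\bL_\tau=\bL_\tau\,\bB_{pe^{-\tau}}$.
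\end{lemma}

\begin{proof}
Only finitely many states are reachable from any given one. So it suffices to prove, for $0<p<1$, that
\begin{equation}\label{eq:Lax}
\bB_pA^L-A^L\bB_p=-p\,\partial_p\bB_p .
\end{equation}
Indeed, \eqref{eq:Lax} implies that $\bL_r\bB_{pe^{-r}}\bL_{\tau-r}$ does not depend on $r\in[0,\tau]$, and the cases $p=0,1$ follow by continuity. Note that the total jump rate of the BHP from $\lambda$ is $|\lambda|$.

Suppose first that $\bB_p(\lambda,\nu)>0$, and let $e_i=\one_{\nu_i<\lambda_{i-1}}$. Summing over the value of the $i$-th row before, respectively after, the BHP jump, we get truncated geometric series:
\[
\frac{(\bB_pA^L)(\lambda,\nu)}{\bB_p(\lambda,\nu)}=\frac{p}{1-p}\sum_{i\ge1}i\,e_i-|\nu|,
\qquad
\frac{(A^L\bB_p)(\lambda,\nu)}{\bB_p(\lambda,\nu)}=\frac{p}{1-p}\sum_{i\ge1}i\,e_{i+1}-|\lambda| .
\]
Their difference is $\frac p{1-p}\sum_ie_i-|\nu|+|\lambda|=-p\,\partial_p\log\bB_p(\lambda,\nu)$, as required.

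Suppose now that $\bB_p(\lambda,\nu)=0$. Both products in \eqref{eq:Lax} vanish at $(\lambda,\nu)$ unless exactly one interlacing inequality fails and the failure has the form $\nu_i<\lambda_i$. In that case $(\bB_pA^L)(\lambda,\nu)=i\prod_{k\ne i}w_k$, because $w_i$ sums to one over the intermediate value of the $i$-th row. Also
\[
(A^L\bB_p)(\lambda,\nu)=i\prod_{k\ne i}w_k\sum_{x=\nu_{i+1}}^{\nu_i}p^{\nu_i-x}(1-p)^{\one_{x>\nu_{i+1}}}=i\prod_{k\ne i}w_k .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:kernel}}

Let $\lambda$ have $l$ rows. It is obtained from $\varnothing$ by applying $\bB_1^{(\lambda_l)},\ldots,\bB_1^{(\lambda_1)}$ in this order. The BHP never increases the number of columns, and it fixes $\varnothing$. Using Lemma \ref{lem:Lax} $l$ times, we get
\[
\bL_\tau(\lambda,\cdot)=\bigl(\bB_p^{(\lambda_l)}\cdots\bB_p^{(\lambda_1)}\bigr)(\varnothing,\cdot),\qquad p=e^{-\tau}.
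\]
Label these steps by the times $-l,\ldots,-1$, and continue at times $0,1,\ldots$ with all columns active. Then the $j$-th column is active from time $-\lambda'_j$ on.

Let $\vartheta(i,j)$ be the time at which the box $(i,j)$ is added, and let $\omega_{ij}$ be the number of failed attempts to add it. The $\omega_{ij}$ are independent and geometric, and
\[
\vartheta(i,j)=\max\{\vartheta(i-1,j)+1,\ \vartheta(i,j-1)\}+\omega_{ij},\qquad\vartheta(0,j)=-\lambda'_j-1,\quad\vartheta(i,0)=-\infty .
\]
Thus $\vartheta(i,j)=i-1+\max_{k\le j}\{G^\omega((1,k),(i,j))-\lambda'_k\}$, and $\{\vartheta\le-1\}$ is the diagram \eqref{eq:kernel}.

For the second assertion we use the relation $\bT_r\bL_\tau=\bL_\tau\bT_{e^{-\tau}r}$ of \cite{PS24}, which is also the Poisson limit of Lemma \ref{lem:Lax}. It shows that the stochastic matrices $\bL_s\bT_{t(1-e^{-s})}$ form a semigroup. Their entrywise derivative at $s=0$ is $A^L+tA^T$. This generator is non-explosive, since $|\lambda|$ increases by one at rate at most $t(|\lambda|+1)$. Therefore it determines the semigroup.\qed

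\subsection{Proof of Theorem \ref{thm:cutoff}}

Put $p=e^{-s}$ and $t'=t-tp$. By Theorem \ref{thm:kernel}, $\bP_s(\varnothing,\cdot)=\mu_{t'}$. At the first of the two times in the statement we have $tp=t^{1/6}\log^5t$. So $d_t(s)\to1$ by the second half of Theorem \ref{thm:memory}.

At the second time, $tp=t^{1/6}\log^{-3}t$. Let $\ell=\lceil4Mtp\rceil$ and $\kappa\sim\bL_s(\lambda,\cdot)$, where $\lambda'_1\le Mt$. By \eqref{eq:kernel} with $k=1$, each of the events $(\ell,1)\in\kappa$ and $(1,\ell)\in\kappa$ forces a sum of $\ell$ of the weights $\omega$ to be at most $Mt$. Such a sum has mean at least $2Mt$, and $\ell\to\infty$. By Chebyshev's inequality, $\PP(\kappa\not\subset Q_\ell)\to0$ uniformly in $\lambda$. Hence \eqref{eq:forget} gives
\[
d_t(s)\le o(1)+\max_{\kappa\subset Q_\ell}\|\bT_{t'}(\kappa,\cdot)-\mu_{t'}\|+\|\mu_{t'}-\mu_t\|\le o(1)+\frac{C}{\log t}.
\]
This completes the proof.\qed

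\section{Scaling limits and entrance laws}\label{sec:limits}

We now derive three further consequences of Theorem \ref{thm:kernel}.

\subsection{Fluctuations of the stationary dynamics}

By \eqref{eq:sheet}, if $\lambda\sim\mu_t$, then $\hh^{t,\rho}[\lambda]$ converges to $\mathcal L(0,0;\cdot,1)$, locally uniformly. Suppose that $\nu$ is obtained from $\lambda\sim\mu_t$ by one of the following two steps.
\begin{itemize}
\item[(B)] Apply $\bL_\tau$, where $q=1-e^{-\tau}<\rho$. Put $t'=pt$, $\ 1-\rho'=(1-\rho)/p$, and $\theta=1-q/\rho$.
\item[(F)] Apply $\bT_{t'-t}$, where $t'=t/\theta$ with a fixed $\theta\in(0,1)$. Put $\rho'=\rho$.
\end{itemize}
In both cases $\nu\sim\mu_{t'}$.

\begin{lemma}\label{lem:step}
There are random functions $S_t$, depending only on the weights used in the step, which converge in law to $\mathcal L(\cdot,\theta;\cdot,1)$ and have the following property. Every subsequential limit $(\hh,S,\hh')$ of $(\hh^{t,\rho}[\lambda],S_t,\hh^{t',\rho'}[\nu])$ satisfies
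\begin{equation}\label{eq:step}
\hh'(y)=\max_x\bigl\{\theta^{1/3}\hh(\theta^{-2/3}x)+S(x,y)\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and $y$. Let $k$ be the column which corresponds to $\theta^{-2/3}x$ in the scaling \eqref{eq:scaling} with parameters $(t,\rho)$. Let $j$ be the column which corresponds to $y$ with parameters $(t',\rho')$, and let $i=\nu'_j$. Since $(i,j)\in\nu$, formulas \eqref{eq:kernel} and \eqref{eq:growth} give $Z\le0$, where
\[
Z=\begin{cases}
i+G^\omega\bigl((1,k),(i,j)\bigr)-\lambda'_k&\text{in case (B)},\\
G\bigl((\lambda'_k+1,k),(i,j)\bigr)-(t'-t)&\text{in case (F)}.
\end{cases}
\]
Let $a,a'$ be the scales in \eqref{eq:scaling} for the two pairs of parameters. Put $D=\theta^{-1/3}a$ in case (B), and $D=\theta^{-1/3}a/\rho$ in case (F). Up to $O(t^{2/3})$, the displacement of the passage time in $Z$ is, respectively,
\[
\frac tp\bigl((\rho-q)^2,\ q(1-\rho)^2\bigr)\qquad\text{or}\qquad(t'-t)\bigl(\rho^2,(1-\rho)^2\bigr).
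\]
Substitute this into the formulas of Section \ref{sec:LPP}. In both cases the fluctuation scale is $(1-\theta)^{1/3}D$, and the transversal coordinates of the two endpoints tend to $(1-\theta)^{-2/3}x$ and $(1-\theta)^{-2/3}y$.

Define $S_t$ by rescaling the passage times near this segment as in \eqref{eq:sheet}. A Taylor expansion shows that in the limit $Z/D$ is the sum of four terms.
\begin{enumerate}
\item The fluctuation of the passage time contributes $S(x,y)+(x-y)^2/(1-\theta)$.
\item The deviation of $\lambda'_k$ from its parabola contributes $\theta^{1/3}\hh(\theta^{-2/3}x)+x^2/\theta$.
\item The deviation of $i$ from its parabola contributes $-\hh'(y)-y^2$. Indeed, the derivative in $i$ of the deterministic part of $Z$ is $1/\theta$ in case (B) and $1/\rho$ in case (F), while $a'=\theta D$ and $a'=\rho D$, respectively.
\item When $\lambda'_k$ and $i$ lie exactly on their parabolas, the deterministic part of $Z$ attains its maximum over $k$, equal to $0$, at $k=pj$ in case (B) and at $k=\theta j$ in case (F). Its second order term contributes $-(x-\theta y)^2/(\theta(1-\theta))$.
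\end{enumerate}
The quadratic terms cancel, so $Z\le0$ gives the inequality $\ge$ in \eqref{eq:step}.

The functions $\hh$ and $S$ are independent. By the scaling and metric composition properties of $\mathcal L$, the right-hand side of \eqref{eq:step} has the law of $\mathcal L(0,0;y,1)$. So does the left-hand side. Hence the two sides are equal almost surely for each $y$, and then for all $y$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KPZ}]
Let $s<s+\tau<0$. By Theorem \ref{thm:kernel}, $\eta^t(s+\tau)$ is obtained from $\eta^t(s)$ by a step (B) with $\rho=\rho_s$ and $\rho'=\rho_{s+\tau}$, followed by a step (F) with $\theta=p$. The product of the two values of $\theta$ is
\[
p\,(1-q/\rho_s)=p^2\rho_{s+\tau}/\rho_s=T_s/T_{s+\tau}.
\]
For finitely many times, all the steps use independent weights. So the limiting sheets are independent of each other and of the first profile.

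The process $T\mapsto T^{-1/3}\mathcal L(0,0;T^{2/3}\,\cdot\,,T)$ satisfies the same recursion \eqref{eq:step} between the times $\theta T$ and $T$, also with independent sheets. This identifies every subsequential limit.
\end{proof}

\subsection{Hydrodynamics}

Let $N[\lambda](z)$ be the number of particles at sites $\ge z$. Thus a box $(i,j)$ belongs to $\lambda$ if and only if $N[\lambda](j-i)\ge i$.

The equation conjectured in \cite[Section 7.2]{PS22} involves the total mass to the right of a point. We therefore assume convergence of this mass, and not only local convergence of the density. Given a profile $\rho_0\colon\mathbb R\to[0,1]$ which is integrable at $+\infty$, put
\begin{gather*}
N_0(z)=\int_z^\infty\rho_0(w)\,dw,\qquad
\mathcal O_0=\{(x,y)\in\mathbb R_{\ge0}^2\colon x\ge N_0(y-x)\},\\
\mathcal O_\tau=\bigcup_{(x',y')\in\mathcal O_0}\bigl\{(x,y)\colon x\ge0,\ y\ge y',\ \sqrt x+\sqrt{q(y-y')}\ge\sqrt{px'}\bigr\},
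\end{gather*}
where $p=1-q=e^{-\tau}$. Let $N_\tau(z)=\min\{x\colon(x,x+z)\in\mathcal O_\tau\}$.

\begin{maintheorem}\label{thm:hydro}
Let $\lambda^\epsilon$ be random diagrams with $\epsilon N[\lambda^\epsilon](z/\epsilon)\to N_0(z)$ in probability for all $z$. Let $\nu^\epsilon$ be the state at time $\tau$ of the BHP started from $\lambda^\epsilon$. Then $\epsilon N[\nu^\epsilon](z/\epsilon)\to N_\tau(z)$ in probability for all $z$. For $\tau>0$, the density $\rho=-\partial_zN_\tau$ is a weak solution of
\begin{equation}\label{eq:PDE}
\partial_\tau\rho=\partial_z\Bigl[\frac{1-\rho}{\rho}\int_z^\infty\rho(\tau,w)\,dw\Bigr],
\end{equation}
where the flux is set to zero at the points with $N_\tau(z)=0$.
\end{maintheorem}

\begin{proof}
The height functions are Lipschitz, so the assumed convergence is locally uniform. Fix $x,y>0$, and let $(i,j)=(\lfloor x/\epsilon\rfloor,\lfloor y/\epsilon\rfloor)$. By \eqref{eq:geom},
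\[
\epsilon\bigl(i+G^\omega((1,k),(i,j))\bigr)\to x^*(y'):=\frac{(\sqrt x+\sqrt{q(y-y')})^2}{p}\qquad\text{as }\epsilon k\to y'\in[0,y].
\]
This convergence is uniform in $k$ by monotonicity.

If $(x,y)\notin\mathcal O_\tau$, then the compact curve $\{(x^*(y'),y')\}$ avoids the closed set $\mathcal O_0$. Then \eqref{eq:kernel} gives $(i,j)\in\nu^\epsilon$ with high probability. If $(x-\delta,y-\delta)\in\mathcal O_\tau$ for some $\delta>0$, then $x^*(y'+\delta)\ge x'+\delta$ for some $(x',y')\in\mathcal O_0$ with $y'+\delta\le y$. So one of the inequalities in \eqref{eq:kernel} fails with high probability. This proves the convergence.

Each set in the union defining $\mathcal O_\tau$ has its own height function, and $N_\tau$ is the minimum of these functions. Where such a function $N$ is positive, it is $C^1$ in $(\tau,z)$. It consists of a part with $\rho=1$ and $\partial_\tau N=0$, and of a part given by $\sqrt N+\sqrt{q(N+z-y')}=\sqrt{px'}$. Implicit differentiation on the second part gives
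\[
\partial_\tau N=-\sqrt{N(N+z-y')/q}=-N(1-\rho)/\rho,\qquad\rho=-\partial_zN .
\]
These derivatives are locally bounded for $\tau>0$, uniformly in $(x',y')$. Hence $N_\tau$ is locally Lipschitz.

At a point of differentiability with $N_\tau>0$, its derivatives agree with those of a minimizing function. At a point of differentiability with $N_\tau=0$, they vanish. Thus $\partial_\tau N_\tau=-N_\tau(1-\rho)/\rho$ almost everywhere, and differentiating in $z$ gives \eqref{eq:PDE}.
\end{proof}

\subsection{Entrance laws}

Following \cite[Section 8.7]{PS22}, call a family $\{M_s\}_{s\in\mathbb R}$ of probability measures on diagrams \emph{coherent} if $M_s\bL_\tau=M_{s-\tau}$ for all $s$ and all $\tau\ge0$.

Let $\Gamma$ be the space of real sequences $\gamma_1\ge\gamma_2\ge\ldots\ge0$, with the product topology. For $\gamma\in\Gamma$, let $\mu^\gamma$ be the law of the diagram
\[
\{(i,j)\colon G((1,k),(i,j))\le\gamma_k\text{ for all }k\le j\}.
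\]
This is TASEP started from $\varnothing$, in which the $k$-th column may grow only during the last $\gamma_k$ units of time. The choice $\gamma_k\equiv t$ gives $\mu_t$.

\begin{maintheorem}\label{thm:entrance}
The formula $M_s=\int_\Gamma\mu^{e^s\gamma}\,\Pi(d\gamma)$ defines a bijection between probability measures $\Pi$ on $\Gamma$ and coherent families. In particular, the family $\{\mu_{e^s}\}$ is extreme.
\end{maintheorem}

\begin{proof}
As $p\to0$, the variables $p\,\omega_v$ converge to exponential ones. In \eqref{eq:kernel}, the event that the diagram equals a given $\nu$ involves finitely many inequalities, and ties have probability zero in the limit. Therefore
\begin{equation}\label{eq:boundary}
\bL_\tau(\lambda,\cdot)\to\mu^\gamma\quad\text{if }\tau\to\infty\text{ and }e^{-\tau}\lambda'_k\to\gamma_k\text{ for every }k .
\end{equation}
The convergence is pointwise, hence also in total variation. Applying it to both sides of $\bL_\tau\bL_r=\bL_{\tau+r}$ gives $\mu^\gamma\bL_r=\mu^{e^{-r}\gamma}$. So each $\Pi$ defines a coherent family.

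Conversely, let $\{M_s\}$ be coherent, and let $\Pi_\tau$ be the law of $(e^{-\tau}\lambda'_k)_{k\ge1}$ under $M_\tau$. The first column under $M_0=M_\tau\bL_\tau$ is a mixture of binomial variables with parameters $(\lambda'_1,e^{-\tau})$. Hence $\{\Pi_\tau\}_{\tau\ge0}$ is tight. Let $\Pi$ be a limit point as $\tau\to\infty$. Then \eqref{eq:boundary} and $M_s=M_\tau\bL_{\tau-s}$ give the required formula for every $s$.

Finally, for fixed $k\le j$ we have $G((1,k),(i,j))/i\to1$ as $i\to\infty$. So under $\mu^{e^s\gamma}$ we have $e^{-s}\lambda'_j\to\gamma_j$ in probability as $s\to\infty$. Thus the family determines $\Pi$.
\end{proof}

\section{Extensions and open questions}\label{sec:open}

\subsection{The cutoff profile}

Theorems \ref{thm:memory} and \ref{thm:cutoff} identify the exponents, but they leave logarithmic gaps which we have not closed.

\begin{question}
Does $t^{1/3}I(t)$ converge to a positive constant? Does $\|\mu_{t+xt^{1/6}}-\mu_t\|$ converge to the distance between two shifted Gaussian laws? A positive answer to the second question would give the cutoff profile of the stationary dynamics started from the step configuration.
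\end{question}

\subsection{Other particle systems}

The averaging argument behind the exponent $1/6$ should apply throughout the KPZ class. The matching upper bound relies on Lemmas \ref{lem:identity} and \ref{lem:lattice}, whose proofs use the special structure of TASEP.

\begin{question}
Does Theorem \ref{thm:memory} hold for ASEP and for $q$-TASEP?
\end{question}

\subsection{Interlacing arrays}

The BHP is a marginal of a dynamics on interlacing arrays \cite[Section 8.2]{PS22}. Theorem \ref{thm:entrance} classifies the coherent families only for this marginal.

\begin{question}
Is there an analogue of \eqref{eq:kernel} for the dynamics on arrays, and what are its extreme coherent families?
\end{question}

\end{document}
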